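\documentclass{amsart}
\usepackage{amssymb,enumerate}
\newcommand{\RR}{\mathbf R}
\newcommand{\sS}{\mathbf S}
\newcommand{\Kk}{\mathcal K}
\newcommand{\eps}{\epsilon}
\newcommand{\Div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{THEOREM}{Theorem}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Helicoidal minimal surfaces of prescribed genus and prescribed twist}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 53A10; Secondary: 49Q05, 53C42}

\begin{abstract}
For every genus $g\ge1$ and every sufficiently small pitch, we find $2g$ properly embedded genus-$g$ minimal surfaces in $\sS^2\times\RR$ with helicoidal ends of that pitch, no two related by an orientation-preserving isometry. We determine exactly how the handles can be divided between the two axes, and we show that the two ends approach different helicoids. As limits we obtain embedded, screw-motion-invariant helicoids in $\RR^3$ of every genus and every twist angle greater than $\pi$, which is the optimal range. For each genus they form a connected family containing a nonperiodic genus-$g$ helicoid.
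\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Helicoids in $\sS^2\times\RR$ were described by Rosenberg \cite{R}. Hoffman, Traizet and White \cite{HTW1} added handles to them. For each genus $g$ and each pitch, they constructed two properly embedded genus-$g$ minimal surfaces whose ends are asymptotic to helicoids of that pitch. They left open whether this pair is unique, and whether the top and bottom ends approach the same helicoid. In \cite{HTW2} they let the radius of the sphere tend to infinity. For examples of even genus that are symmetric about the equator, they proved that at most one neck on each side moves away from both axes. This gave helicoids of every genus in $\RR^3$.

In this paper we answer both questions when the pitch is small. The handles of an example then gather near its two axes, apart from at most one symmetric pair of catenoidal necks at the equator. No equatorial symmetry or parity assumption is needed for this. Conversely, every division of the handles compatible with this description occurs, so there are at least $2g$ examples. For each of them the two ends approach different helicoids.

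Our estimates also hold for periodic examples, uniformly in the period, and this has a consequence in $\RR^3$. Hoffman, Karcher and Wei \cite{HKW} found a translation-invariant genus-one helicoid. Weber, Hoffman and Wolf \cite{WHW} placed it in a continuous family of screw-motion-invariant surfaces that ends at a nonperiodic genus-one helicoid. The twist angle takes every value greater than $\pi$; see also \cite{HW1}. For higher genus, Traizet and Weber \cite{TW} constructed screw-motion-invariant helicoids with twist angle close to $\pi$ and proposed deforming them to nonperiodic ones. Freese \cite{F} extended their construction, again near the degenerate limit. To our knowledge, existence between the two extremes has remained open for $g\ge2$. We prove it for every genus and every twist angle, in a connected family.

The proofs have two parts. The first is an a priori estimate for the positions of the necks. As in \cite{HTW2}, it comes from the vanishing of a horizontal flux. We replace the case analysis and the Alexandrov reflection of that paper by a single normalization that controls all scales. The second part is a product formula for mod $2$ degrees. It factors the total count of \cite{HTW1} into contributions from the two axes and from the region between them, and the factors can then be solved for.

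Section~\ref{prelim} fixes notation and records the results we quote, and section~\ref{main} states the main theorems. Sections~\ref{shape} and~\ref{necks} contain the a priori estimates. In section~\ref{count} we count surfaces and prove theorem~\ref{T1}. Theorems~\ref{T2} and~\ref{T3} are proved in sections~\ref{limits} and~\ref{ends}.

\section{Helicoidal minimal surfaces in $\sS^2\times\RR$}\label{prelim}

\subsection*{Normalization and notation}
We work in $\sS^2(R)\times\RR$ with pitch $2\pi$, so that small pitch means large $R$. Let $X$ and $Y$ be great circles at height $z=0$ meeting orthogonally at $O$ and $O^*$. Let $Z$ and $Z^*$ be the vertical lines through those points. The half-turns about $X$, $Y$, $Z$ are $\rho_X$, $\rho_Y$, $\rho_Z$, and $\sigma_s$ is rotation by $s$ about $Z$ followed by vertical translation by $s$.

Let $r$ be the distance to $Z$, and let $\theta$ be the angle about $Z$, measured from a half $Y^+$ of $Y$. We regard $\theta$ as real-valued, so we work in the universal cover of the complement of the axes. Put
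\[
 t=\log\tan\frac r{2R},\qquad \zeta=t+i\theta,\qquad \ell(t)=\frac R{\cosh t},\qquad u=z-\theta .
\]
The metric is $\ell^2|d\zeta|^2+dz^2$, and $|\ell'|\le\ell$. The symbols $D$, $\Div$, $\Delta$ refer to the flat metric $|d\zeta|^2$. The helicoid $H=\bigcup_s\sigma_sX$ bounds the region $H^+=\{|u|<\pi/2\}$, and $\rho_Y$ changes the signs of $\theta$, $z$ and $u$.

For $h\in(\pi/2,\infty]$, the \emph{edges} are the semicircles
\[
 X^\pm=\{\theta=\mp\tfrac\pi2,\ z=0\},\qquad X_h=\{\theta=h-\tfrac\pi2,\ z=h\},\qquad X_{-h}=\rho_YX_h ,
\]
the last two being absent if $h=\infty$. Let $\Gamma$ be the union of the edges and of $(Z\cup Z^*)\cap\{|z|\le h\}$.

\subsection*{$Y$-surfaces and examples}
Following \cite{HTW1}, a \emph{$Y$-surface} is an open oriented surface on which $\rho_Y$ acts preserving orientation, with quotient a disk. Then $\rho_Y$ acts as $-1$ on first homology. If it has no fixed points, the surface is a pair of disks. If it has $k>0$ fixed points, the surface is connected, has genus $\lfloor (k-1)/2\rfloor$, and has one or two ends according as $k$ is odd or even \cite[5.2, 5.3]{HTW1}. At a fixed point the tangent plane is orthogonal to $Y$.

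\begin{definition}
An \emph{example} of genus $g\ge1$ is an embedded minimal $Y$-surface $S\subset H^+\cap\{|z|<h\}$ with boundary $\Gamma$ such that $P:=S\cap Y^+$ has $g$ points and $M:=\overline{S\cup\rho_ZS}$ is smooth and properly embedded. If $h=\infty$, each end of $M$ is required to be asymptotic to a vertical translate of $H$. The example is \emph{positive} if $X^+$ and the upper half of $Z$ bound a common corner of $S$ at $O$, and \emph{negative} otherwise.
\end{definition}

We also refer to $M$, which has genus $g$, as the example. If $h<\infty$, Schwarz reflection extends $M$ to a complete embedded $\sigma_{2h}$-invariant surface $\widehat M$. If $h=\infty$, we put $\widehat M=M$. These are the surfaces of \cite{HTW1}, with the boundary circles placed on $H$ as in section~7 of that paper.

The function $\theta$ extends to the axes as the limiting angle of $S$. The level sets of $\lambda z-\theta$ are minimal for each $\lambda\in\RR$. By the interior and boundary maximum principles, $\lambda z-\theta$ therefore has no local extremum in $S$, or on the axes away from the corners, unless it is locally constant (compare \cite[\S2]{HW2}).

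\subsection*{Quoted results}
Besides Allard's regularity theorems, we use the following.
\begin{enumerate}[\upshape(F1)]
\item Properly embedded minimal surfaces with locally bounded area and genus subconverge to a smooth embedded minimal surface. The convergence is smooth off a discrete set, and smooth everywhere on components of multiplicity one. The ambient metrics may vary smoothly. See \cite{W4} and \cite[13.1]{HTW1}.
\item Consider minimal surfaces whose boundaries have locally bounded length. The set where their areas blow up cannot be a nonempty proper subset of a connected, properly embedded surface. In $\RR^3$ it cannot be a nonempty subset of a solid cylinder \cite[4.1, 7.5]{W3}.
\item If $|J|/R$ is small, a nonempty minimal surface in (hemisphere)$\times J$ with boundary over the boundary circle projects onto a $4|J|$-dense subset of the hemisphere \cite[A.1]{HTW1}.
\item Fix $h<\infty$, $n\ge1$ and a sign. There are metrics $\gamma_i$ converging smoothly to the product metric, invariant under $\rho_X,\rho_Y,\rho_Z$, for which $H$ and $\{z=\pm h\}$ are minimal and the following holds. The $\gamma_i$-minimal examples of genus $n$ and of the given sign are odd in number, and they have no nonzero $\rho_Y$-invariant Jacobi fields vanishing on $\Gamma$. As $i\to\infty$ they subconverge smoothly to examples for the product metric \cite[8.1, 8.4]{HTW1}.
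\item For fixed $R$ and $g$, examples with $h\to\infty$ subconverge smoothly to an example with $h=\infty$ \cite[15.1]{HTW1}.
\end{enumerate}

\section{The Main Theorems}\label{main}

Given $K$, an example has \emph{type $(a,b)$} if exactly $a$ points of $P$ are within distance $K$ of $O$ and exactly $b$ are within distance $K$ of $O^*$.

\begin{THEOREM}\label{T1}
For each $g\ge1$ and $h_0>\pi/2$ there are constants $K$ and $R_0$ such that the following hold whenever $R\ge R_0$ and $h\in[h_0,\infty]$.
\begin{enumerate}[\upshape(1)]
\item For each of the $2g$ pairs $(a,b)$ of nonnegative integers with
\[
 a+b=g\quad\text{or}\quad a+b=g-2,
\]
there is a genus-$g$ example of type $(a,b)$.
\item If $h\ge\pi$, no other type occurs. When $a+b=g-2$, the two remaining points of $P$ lie on a catenoidal neck. As $R\to\infty$, this neck is at distance $o(R)$ from the equator and has radius $(1+o(1))\,\pi/(2\log R)$.
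\item If $h=\infty$, examples of different types are not congruent by any orientation-preserving isometry.
\end{enumerate}
\end{THEOREM}

In $\RR^3$ we use the same notation, with $R=\infty$. A \emph{symmetric genus-$g$ helicoid of half-period $h$} is a properly embedded minimal surface $\Sigma\subset\RR^3$ that contains $X\cup Z$ and has the following properties. If $h=\infty$, it has genus $g$ and one end, asymptotic to $H$. If $h<\infty$, it is $\sigma_{2h}$-invariant, it meets $\{z=h\}$ in a line, and $\Sigma/\sigma_{2h}$ has genus $g$ and two ends, asymptotic to those of $H/\sigma_{2h}$. The twist angle is $2h$.

\begin{THEOREM}\label{T2}
For every $g\ge1$ and every $h\in(\pi/2,\infty]$, there is a symmetric genus-$g$ helicoid of half-period $h$ in $\RR^3$. Moreover, for each $g$ there is a connected set of such pairs $(h,\Sigma)$ on which $h$ takes every value in $(\pi/2,\infty]$.
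\end{THEOREM}

Here surfaces are topologized by Hausdorff convergence on compact sets. The range is sharp: Hoffman and White \cite[\S3]{HW2} proved that there are no such surfaces with $h\le\pi/2$.

Now let $h=\infty$. On the top end of an example $S$, the function $u$ has a limit $\pi/2-v$. The top and bottom ends of $M$ are then asymptotic to the vertical translates of $H$ by $-v$ and $v$.

\begin{THEOREM}\label{T3}
Every example with $h=\infty$ has $0<v<\pi$, so neither end is asymptotic to $H$. For fixed $g$, we have $v\to0$ uniformly as $R\to\infty$. In particular, for large $R$ the two ends are asymptotic to different helicoids.
\end{THEOREM}

\begin{remark}
We do not prove uniqueness within a type, nor uniqueness of the surfaces in theorem~\ref{T2}. We do not show that the connected set is a curve, or that it contains the surfaces of \cite{TW}. For large pitch, the number of examples and the possibility that $v=\pi/2$ remain open.
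\end{remark}

\section{The shape of an example away from the axes}\label{shape}

This section extends part of \cite[\S16]{HTW1} to periodic examples and to portions of examples. Fix $h_0>\pi/2$ and assume $h\ge h_0$. Put
\[
 \theta_0=\min(\tfrac\pi2,\,h_0-\tfrac\pi2),\qquad \Omega_h=\{-\tfrac\pi2\le\theta\le h-\tfrac\pi2\}.
\]
A $\rho_Y$-invariant surface is \emph{standard} over a symmetric subset $U$ of the $\zeta$-plane if its part over $U$ consists of two sheets, as follows. The \emph{upper sheet} is the graph over $U\cap\Omega_h$ of
\[
 f=\theta+\tfrac\pi2-w,\qquad\text{where } w=0\text{ on }\partial\Omega_h .
\]
The \emph{lower sheet} is its image under $\rho_Y$, and lies below it. Thus $w=\pi/2-u$ on the upper sheet, and $0\le w\le\pi$ if the surface lies in $\overline{H^+}$. Slopes are measured in the ambient metric.

\begin{definition}
A \emph{piece} over an interval $I\subset[-\infty,\infty]$ is either an example, with $I=[-\infty,\infty]$, or, for $h<\infty$, an embedded minimal $Y$-surface $S$ in $\overline{H^+}\cap\{|z|\le h,\ t\in I\}$ with the following properties. It is standard with slope $<1$ over a \emph{collar} of width $3$ at each finite end of $I$. Its boundary consists of $\Gamma\cap\{t\in I\}$ and the curves over the finite ends. Its Schwarz extension is smooth and embedded.
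\end{definition}

For a piece we again write $P=S\cap Y^+$. We let $\delta$ be the flat distance to $P$ in the $\zeta$-plane.

\begin{proposition}\label{structure}
Given $N$ and $\eps>0$, there is a $\Lambda$ with the following property. Let $S$ be a piece over $I$ with $|P|\le N$, and let $J=\{t:\ \ell(t)\ge\Lambda^2,\ (t-1,t+1)\subset I\}$. Then either
\begin{enumerate}[\upshape(a)]
\item $S$ has no points over $\{t\in J,\ |\theta|\le\theta_0/2\}$, or
\item $S$ is standard, with slope $<\eps$, over $\{t\in J,\ \ell\delta\ge\Lambda\}$.
\end{enumerate}
\end{proposition}

The proof uses the following lemma, which will be needed again at a smaller scale.

\begin{lemma}\label{separate}
Let $S_n$ be pieces with $|P_n|$ bounded. Dilate $S_n$ about a point of $Y^+$ by a factor at least $1/\ell$, where $\ell\to\infty$ at that point. Suppose that over a neighborhood of a point $q$, the dilated surfaces converge to the horizontal plane with multiplicity at most two. Suppose also that $q$ is not a limit of points of $P_n$, and that at most one edge has a limit passing through $q$. Then the convergence is smooth near $q$.
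\end{lemma}

\begin{proof}
Apply (F1), after reflecting in the edge if there is one. We get a small disk $\mathcal D$ about $q$ such that the convergence is smooth near $\partial\mathcal D$. The part of $S_n$ over $\mathcal D$ is bounded by at most two closed curves. Each is either a graph over $\partial\mathcal D$ or an arc closed up by a segment of the edge. If no component has two boundary curves, the components converge with multiplicity one and Allard's theorems apply. So suppose a component $V$ has two boundary curves $\gamma$ and $\gamma'$.

If $q\in Y$, take $\mathcal D$ symmetric. Then $\rho_Y$ exchanges $\gamma$ and $\gamma'$. Thus $V/\rho_Y$ is a subsurface of a disk with one boundary curve, and so is a disk. Its unbranched double cover $V$ is disconnected, a contradiction.

If $q\notin Y$, we may assume $\theta>0$ on $\mathcal D$. Let $\beta$ be a closed curve in the interior of $V$, parallel to $\gamma$. Its image bounds a disk in $S_n/\rho_Y$, so $\beta\cup\rho_Y\beta$ bounds a compact region $A\subset S_n$. Since $A$ contains one side of $\beta$, it contains $\gamma$ or $\gamma'$. That curve cannot include part of an edge, so it is a graph over all of $\partial\mathcal D$. Hence $\max_A\theta>\max_{\partial A}\theta$, contrary to the maximum principle.
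\end{proof}

\begin{proof}[Proof of proposition~\ref{structure}]
Suppose the proposition fails for pieces $S_n$ and constants $\Lambda_n\to\infty$. Given $t_n\in J_n$ and angles $\alpha_n$, form a \emph{window}: restrict to $|t-t_n|<1$, apply $\sigma_{-\alpha_n}$, and dilate by $1/\ell(t_n)$. Along a subsequence the metrics converge. Since $|u|\le\pi/2$, the surfaces converge to a subset of $\{z=0\}$.

If the areas are bounded near one point of that plane, then by (F2) they are locally bounded everywhere. The limit multiplicity is then constant between consecutive edges. Across an edge it changes by $\pm1$. Indeed, the number of points on a vertical line changes parity, and the first variation is bounded by the length of the boundary. Across two edges with the same limit it changes by $0$ or $\pm2$.

\emph{Step 1: large angles.} Suppose $h_n\ge2\pi$. Let $\alpha_n$ be the infimum of the $\alpha\ge\pi$ for which $S_n$ is standard with slope $<\eps$ over $\{|t-t_n|\le\frac12,\ |\theta|\ge\alpha\}$. Such $\alpha$ exist: for $h_n<\infty$ because $|\theta|\le h_n+\pi/2$ on $S_n$, and for $h_n=\infty$ because the ends are helicoidal. In the window at $\alpha_n$, the areas are bounded where $\theta>\alpha_n$. So throughout $\{\theta>\pi/2\}$ the multiplicity is $1$ up to the edge $X_h$ and $0$ beyond it. By Allard's theorems the convergence is smooth there. Hence $\alpha_n=\pi$ for large $n$.

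\emph{Step 2: the multiplicity near $Y^+$.} Now use windows at angle $0$. The areas are locally bounded, by step 1 if $h_n\ge2\pi$, and because $|\theta|\le5\pi/2$ on $S_n$ otherwise. Let $h=\lim h_n$. The multiplicity is $0$ for $|\theta|>\max(\frac\pi2,h-\frac\pi2)$ and $1$ for $|\theta|$ between $\frac\pi2$ and $h-\frac\pi2$. In the remaining central strip it is $0$ or $2$. The area of $S_n$ over $\{|t-t_n|<\frac12,\ |\theta|<\theta_0/2\}$ depends continuously on $t_n$, and $J_n$ is an interval. So, along a subsequence, the central multiplicity is the same for all choices of $t_n$. If it is $0$, then (a) holds by monotonicity. Assume it is $2$.

\emph{Step 3: slopes.} We claim that the slope tends to $0$ at any points $x_n\in\overline{S_n}$ with $t\in J_n$, $\theta$ bounded and $\ell\delta\to\infty$. If $\delta(x_n)\to0$, dilate by $1/(\ell\delta)(x_n)$ about the nearest point of $P_n$. The limit is a horizontal plane, of multiplicity at most two by monotonicity, and lemma~\ref{separate} applies. If $\delta(x_n)$ is bounded below, the lemma applies in the window, unless two edges pass through $q=\lim x_n$. By symmetry, this leaves the case where $h=\pi$ and the two edges are $X_h$ and $X^-$.

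Let $\mathcal D$ be a small disk about $q$, and suppose an arc $\beta\subset S_n$ over $\mathcal D$ joins these two edges. Its image is a crosscut of the disk $S_n/\rho_Y$. So $\beta\cup\rho_Y\beta$ divides $S_n$ into two $\rho_Y$-invariant parts. One part has no boundary over a strip $\{t'<t<t''\}$ to the left of $\mathcal D$, and the other has none over such a strip to the right. By (F1), away from finitely many small disks, $S_n$ consists of two connected graphs over $\{|t-t_n|<\frac12,\ |\theta|<\theta_0/2\}$. They are exchanged by $\rho_Y$, so they lie in the same part. Over the strip where that part has no boundary, its limit has constant multiplicity. But the multiplicity is $2$ near $\theta=0$ and $0$ for large $\theta$, a contradiction.

Thus each component of $S_n$ over $\mathcal D$ touches at most one edge. Its multiplicity is $0$ on one side of that edge and so at most $1$ on the other. Allard's boundary theorem gives smooth convergence, and the claim follows.

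For large $n$, the slopes are therefore $<\eps$ over $\{t\in J_n,\ \ell\delta\ge\Lambda_n\}$, and the number of sheets there is given by steps 1 and 2. The sheets are ordered by height. The top one contains $X^+$ and $X_h$, since $u$ is maximal on those edges. So (b) holds, a contradiction.
\end{proof}

Call a sequence of pieces \emph{two-sheeted} if, for each $\eps$, alternative (b) holds for all large $n$. This is the case if the pieces are standard over strips of width $2$ on which $\ell\to\infty$. It is also the case for examples with $h\ge\pi$ and $R\to\infty$: apply (F3) to $S\cap\{|\theta|<\pi/2\}$, which contains $P$.

\section{Catenoidal necks}\label{necks}

\begin{theorem}\label{neck}
Consider a two-sheeted sequence of pieces with $|P|$ bounded; we omit the index. Let $P'\subset P$ be nonempty, with $T:=\min_{P'}\log\ell\to\infty$. Suppose there are intervals $[t^-,t^+]$ such that
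\begin{enumerate}[\upshape(i)]
\item $[t^--2,t^++2]\subset I$, and the points of $P$ in this interval are those of $P'$;
\item $\ell\ge e^{T/2}$ on $[t^-,t^+]$;
\item $P'\subset[t^-+T/4,\ t^+-T/4]$.
\end{enumerate}
Then eventually $P'$ consists of two points, and $t\to0$ at both. After dilation by $(2\log R)/\pi$ about either point, the surfaces converge smoothly to a vertical catenoid with waist radius $1$.
\end{theorem}

The proof occupies most of this section. We pass to subsequences freely, and $C$ denotes constants independent of the index. The notation $a\ll b$ means $a/b\to0$. Put $\delta_0=\theta_0/2$.

\subsection*{A barrier}
The minimal surface equation for the upper sheet is
\begin{equation}\label{mse}
 \Delta w=-\Div F,\qquad F=\Big(1-(1+\ell^{-2}|Df|^2)^{-1/2}\Big)Df .
\end{equation}
Since $\theta$ also solves the minimal surface equation, $w$ solves a homogeneous linear equation, uniformly elliptic where the slope is bounded. Consider the part of $\Omega_h$ where $t^-\le t\le t^+$ and $\delta\ge\delta_0$. There, interior estimates (after reflection in the edges) bound $Dw$ and $D^2w$. So $|\Delta w|\le C\ell^{-2}$, while $\Delta\ell^{-2}\ge2\ell^{-2}$. Let $B$ be the maximum of $w$ where $\delta=\delta_0$ in this region. As $w$ is bounded, the maximum principle gives
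\begin{equation}\label{barrier}
 w\le B+2\arctan\frac{\theta+\pi/2}{t-t^-}+2\arctan\frac{\theta+\pi/2}{t^+-t}+C\max_{[t^-,t^+]}\ell^{-2}.
\end{equation}
In particular, if $t$ is within $T/8$ of $P'$ and $\delta\ge\delta_0$, then
\begin{equation}\label{barrier2}
 w\le B+C(1+|\theta|)/T .
\end{equation}

\subsection*{Normalization}
Regard $u|S$ locally as a function of $\zeta$, with $|Du|=\infty$ where the tangent plane is vertical. Define
\[
 Q=\sup\ \delta\cdot\min(|Du|,\ell),\qquad \mu=\max(B,\,Q,\,1/T),
\]
the supremum being over the points of $S$ within flat distance $\delta_0$ of $P'$. By proposition~\ref{structure} and the interior estimate $|Dw|\le C/\delta$, we have $\mu\le C$. Also $\mu\ell\to\infty$ near $P'$, since $\mu\ge1/T$. By the definition of $Q$, the surface is standard where $2\mu/\ell\le\delta\le\delta_0$. There, shrinking the range slightly for the second estimate,
\begin{equation}\label{grad}
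 |Dw|\le\mu/\delta,\qquad |D^2w|\le C\mu/\delta^2 .
\end{equation}

Divide $P'$ into \emph{clusters}, so that ambient distances are $O(\mu)$ within a cluster and $\gg\mu$ between clusters. Choose a point $t_j$ in the $j$th cluster, and put $\eps_j=\mu/\ell(t_j)\to0$. Fix $c$ so large that the circle $|\zeta-t_j|=c\eps_j$ encloses the cluster and has $\delta\ge c\eps_j/2\ge 10\eps_j$. We take limits at three scales.

\emph{The scale $\eps_j$.} Dilate $S$ by $1/\mu$ about the chosen point. By monotonicity and (F1), the limit is a smooth embedded minimal surface with area ratios at most $2$. By \eqref{grad}, outside a compact set it consists of at most two graphs whose slopes tend to $0$. By Schoen's theorem \cite{Sc}, it is a vertical catenoid or a union of horizontal planes. A plane of multiplicity one through the origin is impossible, because $S$ has a vertical tangent plane at the chosen point. So there are two cases.
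\begin{itemize}
\item The limit is a catenoid, of waist radius $m_j>0$. The convergence is smooth, and the cluster has exactly two points.
\item The limit is a double plane, and we put $m_j=0$. By lemma~\ref{separate}, the convergence is smooth away from the limit of the cluster.
\end{itemize}
In both cases the vertical flux of the upper sheet across $|\zeta-t_j|=c\eps_j$ is $2\pi\mu(m_j+o(1))$. Since $u=0$ on $Y^+$,
\begin{equation}\label{endpoints}
 w(t_j+ic\eps_j)=\tfrac\pi2+O(\mu),\qquad w(t_j+i\delta_0)=O(\mu).
\end{equation}

\emph{Intermediate scales $\eps_j\ll s\ll1$.} By \eqref{mse} and \eqref{grad}, after subtracting constants, the functions $\xi\mapsto w(t_j+s\xi)/\mu$ converge to a harmonic function $\phi$. The convergence is smooth away from the finite limits $\xi_k$ of $(t_k-t_j)/s$, and $|D\phi|\le1/\min_k|\xi-\xi_k|$. Conservation of vertical flux and Liouville's theorem give
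\begin{equation}\label{mid}
 \phi=\text{const}-\sum_k m_k\log|\xi-\xi_k| .
\end{equation}
Consequently, for all such $s$,
\begin{equation}\label{ray}
 -\frac s\mu\,w_\theta(t_j+is)=\sum_k m_k\frac{s^2}{s^2+(t_k-t_j)^2}+o(1).
\end{equation}
Along this ray $\delta=s$, so the left side is bounded by $1$ for $c\eps_j\le s\le\delta_0$.

\emph{The scale $1$.} Now write $h$ for the limit of the half-periods. By \eqref{barrier2} and \eqref{grad}, $w(t_j+\zeta)/\mu$ converges to a harmonic function $\phi$ on $\Omega_h$ with logarithmic poles at the finite limits $a_k$ of $t_k-t_j$. It vanishes on $\partial\Omega_h$ and is $O(1+|\theta|)$ away from the poles. Hence
\begin{equation}\label{top}
 \phi=\sum_k m_kG(\cdot,a_k)+\beta\,(\theta+\tfrac\pi2),
\end{equation}
where $G$ is the Green function of $\Omega_h$. Here $\beta=0$ unless $h=\infty$ and $\mu T$ is bounded. On the line $\theta=0$,
\[
 G(t,a)=\frac12\log\left(1+\frac{\sin^2(\pi^2/2h)}{\sinh^2(\pi(t-a)/2h)}\right),
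\]
which becomes $\frac12\log(1+\pi^2/(t-a)^2)$ when $h=\infty$. In both cases $G$ is a strictly decreasing function of $|t-a|$.

\begin{lemma}
Some $m_j$ is positive.
\end{lemma}

\begin{proof}
Suppose they all vanish. If $\mu T\to\infty$, then \eqref{top} is zero, so $B=o(\mu)$. Also $Q=o(\mu)$. To see this, take points that nearly realize $Q$, and use the limit at the scale $\delta$ of those points: it is a double plane, a constant, or zero. (If $\ell\delta\ll\mu$, there is nothing to prove.) This contradicts the definition of $\mu$.

Hence $\mu=O(1/T)$. Take the cluster where $\log\ell$ is least. Integrating \eqref{ray} and using \eqref{endpoints} gives
\[
 \tfrac\pi2=o(\mu)\log(1/\eps_j)+O(\mu).
\]
Since $\log(1/\eps_j)=O(T)$, the right side tends to $0$, a contradiction.
\end{proof}

\subsection*{Forces}
The next lemma follows the flux method of \cite{HTW2}.

\begin{lemma}\label{one}
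Exactly one $m_j$ is positive, and for that cluster $t_j\to0$.
\end{lemma}

\begin{proof}
Fix a cluster $j$ and let $\kappa=\cosh\zeta/\cosh t_j$. The field $\chi=\Re\kappa\,\partial_t+\Im\kappa\,\partial_\theta$ is the Killing field that rotates the sphere along $Y$. It is $\rho_Y$-invariant, and $\rho_Y$ acts as $-1$ on $H_1(S)$. So its flux across every closed curve in $S$ is zero.

Let $\mathcal L(p)=\ell\sqrt{\ell^2+|p|^2}$ be the area integrand. For a circle $\gamma$ in the domain of the upper sheet, with flat unit normal $\nu$, the vanishing of the flux reads
\[
 \int_\gamma\mathcal L\,\chi\cdot\nu-(\chi\cdot Df)\,\mathcal L_p\cdot\nu=0 .
\]
Expand $\mathcal L$ in powers of $|p|^2/\ell^2$. The term $\int_\gamma\ell^2\chi\cdot\nu$ vanishes because $\chi$ is divergence-free on the sphere. The quadratic term is $-2\Im\int_\gamma\kappa f_\zeta^2\,d\zeta$. Since $f_\zeta=-i/2-w_\zeta$, we get
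\begin{equation}\label{force}
 \Im\int_\gamma\kappa w_\zeta^2\,d\zeta=-\Re\int_\gamma\kappa w_\zeta\,d\zeta+O\Big(\int_\gamma\ell^{-2}|Df|^4\Big).
\end{equation}

Let $s$ be an intermediate scale or $1$. Let $\gamma$ have radius a small fixed multiple of $s$ and surround one pole of the limit $\phi$ at that scale. The last term in \eqref{force} is at most $Cs\ell^{-2}(1+\mu/s)^4=o(\mu^2/s)$.

To estimate the linear term, deform $\gamma$ to the circles $|\zeta-t_k|=c\eps_k$ inside it. On such a circle we may subtract from $\kappa$ the real constant $\kappa(t_k)$, because $\Re\int w_\zeta\,d\zeta=\frac12\int dw=0$. So each circle contributes $O(\eps_k\mu)=O(\mu^2/\ell)$. By Green's formula, the region between the circles contributes at most $\int|\Im\kappa|\,|\Delta w|$. There $|\Im\kappa|\le C\delta$, and \eqref{mse} and \eqref{grad} give $|\Delta w|\le C\ell^{-2}(1+\mu/\delta)^3/\delta$. The integral is therefore $O(\ell^{-2}+\mu^2/\ell)$. Since $\mu\ell\to\infty$, the linear term is $o(\mu^2)$.

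Now multiply \eqref{force} by $s/\mu^2$ and pass to the limit. Write $\phi=-m\log|\cdot-a|+V$ near the pole $a$, with $m>0$ and $V$ harmonic. The residue theorem gives
\begin{equation}\label{balance}
 2V_t(a)=\begin{cases}0&\text{at an intermediate scale,}\\ m\lim\tanh t_k&\text{at the scale $1$,}\end{cases}
\end{equation}
where $k$ is any cluster converging to the pole. Use \eqref{mid} and \eqref{top}, discarding poles of mass zero. Neither the term $\beta(\theta+\pi/2)$ nor the regular part of $G(\cdot,a)$ contributes to $V_t(a)$. So $V_t\ge0$ at the leftmost pole and $V_t\le0$ at the rightmost, with strict inequalities if there is more than one pole.

If two clusters of positive mass had $|t_j-t_k|\to0$, then $s=|t_j-t_k|$ would be an intermediate scale with more than one pole, contrary to \eqref{balance}. At the scale $1$, the quantity $\lim\tanh t_k$ is nondecreasing from left to right. So \eqref{balance} forces a single pole, with $t_k\to0$. Thus every cluster of positive mass has $t_k\to0$, and there is only one.
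\end{proof}

\begin{proof}[Proof of theorem~\ref{neck}]
Let $m_1$ be the positive mass. Integrating \eqref{ray} for this cluster gives
\[
 \tfrac\pi2+O(\mu)=(m_1+o(1))\,\mu\log(1/\eps_1).
\]
Now $\ell(t_1)\sim R$ and $1/\log R\le1/T\le\mu\le C$. Hence
\begin{equation}\label{radius}
 m_1\mu\sim\frac\pi{2\log R}.
\end{equation}

It remains to rule out a second cluster $j$, which would have $m_j=0$. Let $d=|t_j-t_1|$. If $d$ is bounded below, \eqref{ray} and \eqref{endpoints} give $\pi/2=o(\mu)\log(1/\eps_j)+O(\mu)$. The right side tends to $0$ by \eqref{radius}, which is absurd. If $d\to0$, integrate \eqref{ray} only up to $s=d$:
\begin{align*}
 w(t_1+id)&=\tfrac\pi2-(m_1+o(1))\,\mu\log(d/\eps_1),\\
 w(t_j+id)&=\tfrac\pi2-o(\mu)\log(d/\eps_1).
\end{align*}
On the segment joining these two points we have $\delta\ge d$. So by \eqref{grad} the two values differ by at most $\mu$. This is impossible, since $d/\eps_1\to\infty$.
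\end{proof}

Given a large number $L$ and $R\ge L^3$, define $t_0<0$ by $\ell(t_0)=L$.

\begin{corollary}\label{gap}
Given $N$, the following hold for all sufficiently large $L$, all $R\ge L^3$, and all pieces with $|P|\le N$.
\begin{enumerate}[\upshape(1)]
\item For an example with $h\ge\pi$, the set $P\cap\{\ell>L^{1/3}\}$ is empty or consists of two points with $|t|\le1$. The example is standard with slope $<1$ over $\{\,|\,|t|-|t_0|\,|\le3\}$.
\item For a piece over $[-\infty,t_0+1]$, if $\ell\le L^{1/2}$ on $P$, then $\ell\le L^{1/3}$ on $P$.
\item For a piece over $[t_0,-t_0]$, if $\ell\ge L^2$ on $P$, then $P$ is empty or consists of two points with $|t|\le1$.
\end{enumerate}
\end{corollary}

\begin{proof}
Take a sequence of counterexamples with $L\to\infty$; it is two-sheeted. Pass to a subsequence along which $\ell$ is bounded or tends to infinity at each point of $P$, and let $P'$ consist of the points of the second kind. If $P'$ is nonempty, define $t^-<0<t^+$ by $\log\ell(t^\pm)=2T/3$, except that in case (2) take $t^+=t_0-1$. Since $|\ell'|\le\ell$, the hypotheses of theorem~\ref{neck} hold. The assertions about $P$ follow, a contradiction. The last assertion of (1) then follows from proposition~\ref{structure}.
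\end{proof}

\section{Counting examples of each type: the proof of theorem~\ref{T1}}\label{count}

We may assume $h_0\le\pi$. Fix $N=2g$, a large $L$, and $R\ge L^3$, and let $h\in[h_0,\infty)$. The idea is to cut an example into three overlapping pieces and then gradually switch off the interaction between them. The overlaps are used as in the Schwarz alternating method.

\subsection*{The coupled problem}
For $\tau\in[0,1]$ and $a+k+b\le N$, let $\Kk_\tau(a,k,b)$ be the set of triples $(S^-,S^0,S^+)$ of pieces over
\[
 [-\infty,t_0+1],\qquad [t_0,-t_0],\qquad [-t_0-1,\infty]
\]
with the following properties. They meet $Y^+$ in $a$, $k$ and $b$ points, respectively. At these points $\ell<L^{1/2}$ for $S^\pm$ and $\ell>L^2$ for $S^0$. Finally, their upper sheets satisfy
\begin{equation}\label{couple}
 w^\pm=\tau w^0\quad\text{on } t=\mp(t_0+1),\qquad\qquad w^0=\tau w^\pm\quad\text{on } t=\mp t_0 .
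\end{equation}
By corollary~\ref{gap}, the set is empty unless $k\in\{0,2\}$.

When $\tau=1$, the graphs over each overlap have the same boundary values and therefore coincide. So if $a+k+b\ge1$, a triple in $\Kk_1(a,k,b)$ is an example of genus $a+k+b$. It has type $(a,b)$ with $K=2L^{1/3}$. Conversely, by corollary~\ref{gap}, every example with $h\ge\pi$ and genus at most $N$ arises in this way.

The sign of this example is $(-1)^a$. To see this, follow the boundary of $S^-$ from $X^+$ through the corner at $O$. In the positive case it continues up $Z$, out along $X_h$, and back along the upper sheet to $X^+$. So the $Y$-surface $S^-$ has two ends, and $a$ is even. In the negative case the boundary is a single curve, and $a$ is odd.

Let $G=\{\mathrm{id},\rho_X,\rho_Y,\rho_Z\}$. The Schwarz extension of a piece descends to a compact $G$-invariant surface with smooth boundary in $(\sS^2(R)\times\RR)/\sigma_{2h}$. We regard the minimal surface equation together with \eqref{couple} as a problem for triples of such $G$-invariant surfaces. The ambient quotient depends smoothly on $h$.

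\begin{lemma}\label{compact}
As $(\tau,h)$ ranges over a compact set, the union of the sets $\Kk_\tau(a,k,b)$ is compact in the smooth topology. It is relatively open in the set of all solutions of this problem.
\end{lemma}

\begin{proof}
\emph{Compactness.} The boundary values in \eqref{couple} are taken from the interior of another collar. So all their derivatives are bounded independently of $L$. Boundary estimates then show that the slope is at most $C/L$ within distance $1$ of each end. On the rest of the collars, proposition~\ref{structure} applies. Thus for large $L$ the slopes on the collars are at most $1/2$. By corollary~\ref{gap}, the strict inequalities imposed on $P$ also hold with room to spare.

The boundaries have bounded length, so the areas are bounded by the flux estimate \cite[14.1]{HTW1}. Apply (F1) to the extended surfaces. By the maximum principle for $z$, every component of the limit meets a collar. Over a collar, an extended surface consists of two multigraphs, which continue the upper and lower sheets. These cannot have the same limit. Indeed, at $\theta=\min(\frac\pi2,h-\frac\pi2)$ one sheet has an edge, where $u=\pm\pi/2$. The other limit sheet cannot take that value there, by its own boundary condition or by the strong maximum principle. So the convergence has multiplicity one, is smooth, and preserves all the defining conditions.

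\emph{Openness.} Nearby $G$-invariant surfaces still contain the axes and edges, and their pieces have the same topology. Only the inequalities $|u|\le\pi/2$ and $|z|\le h$ need proof. Suppose the maximum of $u$ over the three pieces exceeds $\pi/2$. It is not attained on an edge, or at a corner on an axis. By the maximum principle, it is attained over an end of one of the intervals. There \eqref{couple} expresses $u$ as a convex combination, with weights $1-\tau$ and $\tau$, of $\pm\pi/2$ and a value of $u$ at an interior point of another piece. So the maximum is also attained at an interior point, which is impossible. The same argument applies to $z$, and the lower bounds follow by symmetry.
\end{proof}

\subsection*{The degree}
Write nearby invariant surfaces as $C^{2,\alpha}$ graphs along a transverse line field that is vertical over the collars. Our problem then becomes a Fredholm equation of index $0$. For $\tau=0$ it is a Dirichlet problem. The coupling terms are traces on interior curves, which act compactly on solutions of the Jacobi equation, so they do not change the index.

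A compact, relatively open set of solutions therefore has a mod $2$ degree \cite{Sm,W1,W2}. This is the parity of the number of nearby solutions after a small perturbation that makes them nondegenerate. The degree is additive, it is multiplicative for uncoupled systems, and it is constant in compact, relatively open one-parameter families.

By lemma~\ref{compact}, the degree of $\Kk_\tau(a,k,b)$ is independent of $\tau$ and $h$. At $\tau=0$ the three problems are uncoupled, and reflection in the equator identifies the first with the third. Hence
\begin{equation}\label{product}
 \deg\Kk_\tau(a,k,b)=d_a\,e_k\,d_b\in\mathbf Z/2,
\end{equation}
where $d_a$ and $e_k$ are the degrees of the separate problems, and $e_k=0$ unless $k\in\{0,2\}$.

Moreover $d_0=e_0=1$. Indeed, a piece that misses $Y^+$ is a pair of disks. When $\tau=0$, the maximum principle gives $u\equiv\pi/2$ on the disk containing the upper sheet. So there is exactly one solution. It is a compact portion of a half-helicoid and is strictly stable, because the half-helicoids form a foliation.

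\begin{lemma}\label{total}
For $1\le n\le N$ and each sign $s$,
\[
 \sum_{a+k+b=n,\ (-1)^a=s}d_a\,e_k\,d_b=1\quad\text{in }\mathbf Z/2 .
\]
\end{lemma}

\begin{proof}
Take $h=2\pi$ and $\tau=1$. The left side is the degree, in the coupled problem, of the set $\mathcal M$ of all examples of genus $n$ and sign $s$. We can also regard $\mathcal M$ as a set of solutions of the Dirichlet problem for $G$-invariant surfaces bounded by $H\cap\{|z|=h\}$.

The two degrees agree. By unique continuation, we can achieve nondegeneracy using $G$-invariant changes of metric supported away from the collars and from $\{|z|=h\}$; see \cite{W2}. For such metrics, the solutions of the two problems correspond, by Schwarz reflection and uniqueness of graphs over the overlaps. So do their Jacobi fields, since those graphs are strictly stable.

We compute the Dirichlet degree with the metrics $\gamma_i$ of (F4). For large $i$, the surfaces counted in (F4) lie near $\mathcal M$. Conversely, let $M'$ be an invariant $\gamma_i$-minimal surface near some $M\in\mathcal M$. Then $M'$ contains $\Gamma$. By the Hopf lemma, $M$ is transverse to $H$ along $\Gamma$ except at the corners. At a corner, $\widehat M\cap H$ consists of exactly two crossing curves, so the contact has order exactly one. Both properties persist under $C^2$-small perturbations that contain $\Gamma$. So $M'$ meets $H$ in the same set as $M$ does, and is one of the surfaces counted in (F4). These are nondegenerate and odd in number.
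\end{proof}

\begin{proposition}\label{odd}
We have $e_2=1$, and $d_a=1$ for $0\le a\le g$.
\end{proposition}

\begin{proof}
Lemma~\ref{total} with $n=1$ and $s=-1$ gives $d_1=1$. Adding the identities for the two signs gives
\[
 \Big(\sum_a d_ax^a\Big)^2(1+e_2x^2)\equiv1\pmod{x^{2g+1}}
\]
over $\mathbf Z/2$. The square equals $\sum_a d_ax^{2a}$. Hence $d_a=e_2d_{a-1}$ for $1\le a\le g$. The case $a=1$ gives $e_2=1$, and the rest follows by induction.
\end{proof}

\begin{proof}[Proof of theorem~\ref{T1}]
By \eqref{product} and proposition~\ref{odd}, $\Kk_1(a,k,b)$ has degree $1$ whenever $a+k+b=g$ and $k\in\{0,2\}$. This proves (1) for $h<\infty$. For $h=\infty$, apply (F5); the type is preserved because of the gap in corollary~\ref{gap}. Assertion (2) follows from that corollary and theorem~\ref{neck}.

For (3), we argue as in \cite[Appendix~B]{HTW1}. The only vertical lines in $M$ are $Z$ and $Z^*$, since $M\cap H=X\cup Z\cup Z^*$. The only horizontal great circle in $M$ that meets $Z$ is $X$. (Another one at height $0$ would make $M$ singular, and one at a different height would force infinite genus.) So a congruence between examples preserves $Z\cup Z^*$, $X$ and $Y$. The ends wind with opposite handedness about the two axes, so an orientation-preserving congruence cannot exchange them. It therefore fixes $O$ and $O^*$. Since $M\cap Y$ has $2a+1$ points within distance $K$ of $O$ and $2b+1$ within distance $K$ of $O^*$, the congruence preserves the type.
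\end{proof}

\begin{corollary}\label{continuum}
For every $h_1\in(h_0,\infty)$, there is a compact connected set of examples in $\bigcup_{h_0\le h\le h_1}\Kk_1(g,0,0)$ on which $h$ takes both values $h_0$ and $h_1$.
\end{corollary}

\begin{proof}
Otherwise this compact set has an open and closed subset that contains all its elements with $h=h_0$ and none with $h=h_1$. That subset would have degree $1$ at $h_0$ and $0$ at $h_1$.
\end{proof}

\section{Convergence to helicoidal surfaces in $\RR^3$: the proof of theorem~\ref{T2}}\label{limits}

Identify the complement of $Z^*$ with $\RR^3$ by stereographic projection, normalized to be isometric along $Z$.

\begin{lemma}\label{limit}
Let $S_n$ be a two-sheeted sequence of examples of bounded genus, with $R_n\to\infty$ and $h_n\to h\in(\pi/2,\infty]$. Suppose that $a$ points of $P_n$ stay bounded in $\RR^3$ and the others tend to infinity. Then a subsequence of the $\widehat M_n$ converges smoothly to a symmetric genus-$a$ helicoid of half-period $h$.
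\end{lemma}

\begin{proof}
By proposition~\ref{structure}, there is an $r_0$ such that for each $r_1>r_0$ and all large $n$, the surface $\widehat M_n$ consists of two multigraphs of small slope over $r_0\le r\le r_1$. By (F2), the areas are locally bounded everywhere, so (F1) gives a limit $\Sigma$. Every component of $\Sigma$ leaves the cylinder $r\le r_0$, by the halfspace theorem \cite{HM}. The two multigraphs have different limits, as in the proof of lemma~\ref{compact}. So the convergence is smooth with multiplicity one. The surface $\Sigma$ is not planar, so it is connected \cite{HM}.

Let $M=\Sigma\cap\{|z|<h\}$. The quotient of $M_n\cap\{r<r_1\}$ by $\rho_Y$ is a disk, since it is cut from the disk $M_n/\rho_Y$ by crosscuts. By the maximum principle, a simple closed curve in this quotient bounds a disk on which $|z|$ is no larger than on the curve. It follows that $M/\rho_Y$ is simply connected. Thus $M$ is a $Y$-surface with $2a+1$ fixed points, so it has genus $a$ and one end.

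If $h=\infty$, then $\Sigma$ is asymptotic to a helicoid by \cite{MR,BB}. That helicoid is $H$, because $\Sigma$ contains $X\cup Z$ and $|u|\le\pi/2$ on the limit of the $S_n$.

If $h<\infty$, then $\Sigma\cap\{z=h\}$ is a line by the maximum principle. The quotient $\Sigma/\sigma_{2h}$ is obtained by gluing the two boundary lines of $M$. It is orientable and has two ends and Euler characteristic $-2a$, so its genus is $a$. On the end, $w$ is a bounded solution of a uniformly elliptic equation in a half-strip, and it vanishes on both sides. Hence $w$ and its derivatives tend to $0$, and the ends are asymptotic to $H$.
\end{proof}

Combined with theorem~\ref{T1}, the lemma completes the description of limits in \cite[Theorem~2]{HTW1}. The limits at $O$ and $O^*$ of nonperiodic genus-$g$ examples have genera adding up to $g$ or $g-2$, and every such pair of genera occurs.

\begin{proof}[Proof of theorem~\ref{T2}]
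For each $n$, apply corollary~\ref{continuum} with $h_0=\pi/2+1/n$ and $h_1=n+\pi$, choosing $L_n\to\infty$ sufficiently large and $R_n=L_n^3$. This gives continua $\mathcal C_n$ of pairs $(h,\widehat M)$ in $[\pi/2,\infty]\times\mathcal F$. Here $\mathcal F$ is the compact metrizable space of closed subsets of $\RR^3$. A subsequence converges to a continuum $\mathcal C$ that meets both $\{h=\pi/2\}$ and $\{h=\infty\}$.

Let $(h,\Sigma)\in\mathcal C$ with $h>\pi/2$. It is a limit of examples in $\mathcal C_n$ whose half-periods are bounded away from $\pi/2$. These are standard over the collars, so they form a two-sheeted sequence. Their $g$ points on $Y^+$ satisfy $t<0$ and $\ell<L_n^{1/2}\ll R_n$. By theorem~\ref{neck}, applied as in corollary~\ref{gap}, none of these points tends to infinity. By lemma~\ref{limit}, $\Sigma$ is a symmetric genus-$g$ helicoid of half-period $h$.

Finally, take a component of $\mathcal C\cap\{h>\pi/2\}$ that contains a point with $h=\infty$. By the boundary bumping theorem for continua, its closure meets $\{h=\pi/2\}$. So $h$ takes every value in $(\pi/2,\infty]$ on this component.
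\end{proof}

\section{The ends: the proof of theorem~\ref{T3}}\label{ends}

Let $S$ be an example with $h=\infty$, and write $w=\pi/2-u$ on all of $\overline S$. Fix $c>0$. For $\eta>0$, the functions $w\pm\eta z$ satisfy the maximum principle of section~\ref{prelim} on $\overline S\cap\{z\ge c\}$, and they tend to $\pm\infty$ on the end. So $w+\eta z$ attains its minimum, and $w-\eta z$ its maximum, at height $c$. Letting $\eta\to0$ gives
\begin{equation}\label{squeeze}
 \min_{z=c}w\le v\le\max_{z=c}w .
\end{equation}
We have $0<w<\pi$ at height $c$, including at the points on the axes, by the strong and boundary maximum principles. Hence $0<v<\pi$.

Now take genus-$g$ examples $S_n$ with $R_n\to\infty$, and fix $\eta>0$. By lemma~\ref{limit}, along a subsequence they converge near each axis to a surface asymptotic to $H$. On the top end of each limit, $w$ tends to $0$ rather than to $\pi$, because that end contains the far part of $X^+$. Choose $c>2\pi$ so that $w<\eta$ at height $c$ on both limits. Then for each fixed $\Lambda$,
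\[
 w_n\le\eta+o(1)\quad\text{on }\{z=c,\ \ell\le\Lambda\}.
\]

For the remaining points, take $\Lambda$ large and apply \eqref{barrier} on the interval where $\ell\ge\Lambda^{1/2}$. If that interval contains no points of $P_n$, then \eqref{barrier} holds with $B=0$. Otherwise it contains only the equatorial neck, and $B\le\mu\to0$ by \eqref{radius}. Since $|\theta|\le c+\pi/2$ at height $c$, we obtain
\[
 w_n\le\frac{C(1+c)}{\log\Lambda}+o(1)\quad\text{on }\{z=c,\ \ell\ge\Lambda\}.
\]
Taking $\Lambda$ large and using \eqref{squeeze} gives $\limsup v_n\le\eta$. Thus $v\to0$ uniformly as $R\to\infty$.

The translates of $H$ by $v$ and $-v$ coincide only if $2v$ is a multiple of $\pi$. They are therefore distinct once $0<v<\pi/2$. \qed

\end{document}
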